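\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fb}{\mathfrak{b}}
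\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Whit}{\mathsf{Whit}}
\renewcommand{\mod}{\text{\textendash}\mathsf{mod}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Vac}{\mathrm{Vac}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Mat}{Mat}
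\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Casselman-Shalika with wild ramification]{The geometric Casselman-Shalika equivalence for $GL_n$ with wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a Langlands dual description of Whittaker D-modules on the affine Grassmannian of $GL_n$ with a level structure of arbitrary order $r$. Those that are weakly equivariant for $GL_n(k[t]/t^r)$ are equivalent to quasicoherent sheaves on the stack of connections on the formal disc with a pole of order at most $r$. No genericity condition is imposed on the connection.

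The equivalence comes from a monoidal Satake functor of level $r$, which we construct by fusion. The proof degenerates both sides to Hilbert schemes of points in the plane.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{What do we prove?}

Let $G=GL_n$ and fix an integer $r\geq 1$. Write $K_r\subset \fL^+G$ for the $r$-th congruence subgroup, and put $G_r=\fL^+G/K_r$. This paper does three things:
\begin{itemize}
\item It constructs a Satake functor at level $K_r$, whose source is the category of sheaves on a stack of irregular connections.
\item It shows that the Whittaker category at level $K_r$ is a free module of rank one over that category.
\item It attaches to every meromorphic connection on the disc a categorical representation of the loop group $\fL G$ whose Whittaker model is $\Vect$.
\end{itemize}

The objects involved are
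\[
\sP_r:=\DD(\fL G/K_r)^{G_r,w},\qquad
\sH_r:=\DD(K_r\backslash \fL G/K_r)^{G_r\times G_r,w},\qquad
\sY_r:=t^{-r}\fg[[t]]dt/\fL^+G .
\]
The superscript $w$ denotes weak equivariance. Imposing it loses no information, since $\DD(\fL G/K_r)$ is recovered from $\sP_r$ and its action of $\Rep(G_r)$. The quotient defining $\sY_r$ is by the gauge action, and there $G$ plays the role of its own dual group.

\begin{theorem}\label{t:intro}
For all $n$ and $r$, there is a monoidal functor $\Sat_r:\QCoh(\sY_r)\to \sH_r$, built from the minuscule Hecke correspondence at a moving point. Acting on the Whittaker vacuum object gives an equivalence
\[
\QCoh(\sY_r)\ \xrightarrow{\ \sim\ }\ \Whit(\sP_r).
\]
\end{theorem}

The functor is constructed in \S\ref{s:functor}, and the equivalence is Theorem \ref{t:main}.

Our starting point is the work of Campbell and Raskin \cite{CR}. Following Gaitsgory and Lurie, they obtain derived Satake and its parabolic variants from the action of Hecke categories on a Whittaker category. The dual group enters their argument through the geometric Casselman-Shalika equivalence $\Whit(\DD(\Gr_G))\simeq\Rep(\check G)$ of \cite{FGV}. This is the case $r=0$ of the statement above. The local geometric Langlands program \cite{FG} allows arbitrary ramification, so it calls for such an equivalence at every level.

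At Iwahori level there is the theorem of Arkhipov and Bezrukavnikov \cite{AB}. Dhillon and Taylor \cite{DT} extended it to Betti families of tame monodromies, and Nam \cite{Na} studies it in the setting of factorization modules. For tori, all levels are covered by local class field theory (\cite{Bei}, \cite{HR}, and \cite{CR} \S 7). Frenkel \cite{Fr} asked for an irregular counterpart of the coherent descriptions available in the tame case. The introduction to \cite{R1} explains the obstacles: the D-modules are no longer holonomic, and the spectral stack is no longer of finite type. More recently, \cite{CFGY} and \cite{Bo} embed the automorphic side and the restricted spectral side, respectively, into categories of factorization modules. They do not identify the two sides.

To our knowledge, Theorem \ref{t:intro} is the first local Langlands equivalence for a nonabelian group that covers all connections of a given pole order. In particular, it includes nilpotent leading terms and families in which the slopes jump.

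\begin{rem}
For $r=1$, fixing a regular integral central character turns $\sP_1$ into D-modules on the affine flag variety. Fixing regular integral eigenvalues of the residue turns $\sY_1$ into the Springer resolution modulo $G$. Thus this case is a de Rham family version of \cite{AB}, although we do not compare the two functors.
\end{rem}

\subsection{Applications}\label{ss:apps}

For any category $\sC$ acted on by $\fL G$, the functor $\Sat_r$ makes $\QCoh(\sY_r)$ act on $(\sC^{K_r})^{G_r,w}$. In the other direction, an affine scheme $S$ with a map $\sigma:S\to\sY_r$ defines a categorical representation
\[
\Pi_\sigma:=\sP_r\underset{\QCoh(\sY_r)}{\otimes}\QCoh(S).
\]
The following consequences of the theorem are proved in \S\ref{ss:cor}.

\begin{corollary}\label{c:mult}
We have $\Whit(\Pi_\sigma)\simeq\QCoh(S)$. In particular, for a single connection $\sigma$ the representation $\Pi_\sigma$ is nonzero and its Whittaker model is $\Vect$.
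\end{corollary}

\begin{corollary}\label{c:biwhit}
The bi-Whittaker category $\End_{\fL G}(\Whit(\DD(\fL G)))$ admits monoidal functors to $\QCoh(\sY_r)$ for all $r\geq1$, and these functors are jointly conservative.
\end{corollary}

\begin{corollary}\label{c:functions}
The algebra $R\Gamma(\sY_r,\sO)$ is the endomorphism algebra of the Gelfand-Graev module of $\fg[t]/t^r$. It lies in degree $0$ and is a polynomial algebra on $nr$ generators.
\end{corollary}

We treat only $GL_n$, and we describe the Whittaker module of $\sH_r$ rather than $\sH_r$ itself. We also do not address how $\Pi_\sigma$ changes under meromorphic gauge transformations of $\sigma$.

\subsection{The heuristic}

Multiplication by $t^r$ turns a Higgs field with a pole of order $r$ into a regular one. Consequently, the classical limit of each side of Theorem \ref{t:intro} is independent of $r$. For $r=0$, Hodge theory controls the classical limits of the Hecke kernels. This suggests the following plan.
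\begin{enumerate}
\item Present $\QCoh(\sY_r)$ as the universal symmetric monoidal category carrying a module of rank $n$ over the algebra $k\langle t,y\rangle/([y,t]=t^r)$.
\item Let this algebra act on a minuscule Hecke functor of level $r$. Use the classical limit to show that the powers of this functor are flat over the space of moving points. Commutativity then extends from the unramified locus across codimension two.
\item Compare $\Hom$ complexes in the classical limit, where both are computed on Hilbert schemes.
\end{enumerate}

Several ideas here come from earlier work. The use of Springer theory to build Whittaker sheaves for $GL_n$ is due to Laumon \cite{La}. Arinkin \cite{Ar} used the isospectral Hilbert scheme in the classical limit of the global correspondence; see also \cite{To}. The link between that scheme and Hodge filtrations on Springer sheaves is due to Ginzburg \cite{Gi} and Gordon \cite{Go}. The group $I$ in \S\ref{ss:first} is conjugate to one of Raskin's adolescent Whittaker subgroups \cite{R2}. Our filtration arguments are modeled on those of Kostant \cite{Ko}.

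\subsection{Notation and conventions}\label{ss:notation}

The ground field is $k=\mathbb{C}$. DG categories are cocomplete, and all functors are derived. We use the formalism of loop group actions from \cite{Ber}. From now on $r$ is fixed, and we write $\sP,\sH,\sY,\Sat$ without the subscript.

Let $\fn\subset\fb\subset\fg$ be the strictly upper triangular and the upper triangular matrices, and let $N$ be the group with Lie algebra $\fn$. Let $e_1,\dots,e_n$ be the standard basis, and put $f=\sum_i E_{i+1,i}$. A subscript $r$ denotes points over $k[t]/t^r$, as in $\fg_r$ or $N_r$. We use the pairing
\[
\langle a,b\rangle=\Res\,\tr(ab)\,t^{-r}dt
\]
on $\fg((t))$. We also use it on matrices over $k(t)$, where residues are summed over $\bA^1$. It identifies $\fg_r^*$ with $\fg_r$. For lattices $L$ and $L'$, we have $\Hom(L,L')^\perp=t^r\Hom(L',L)$.

The Whittaker character of $\fL N$ is $\psi=\langle f,-\rangle$. It is conjugate under the loop torus to the usual one. We put $\Whit(\sC)=\sC^{\fL N,\psi}$. This agrees with Whittaker coinvariants (\cite{Ber}, \cite{R2}), so $\Whit$ commutes with colimits and tensor products. We work with right D-modules and right $\fg_r$-modules. The sign of the exponential is chosen so that $(N_r,\psi)$-equivariance means that $\xi-\psi(\xi)$ is locally nilpotent on cohomology for all $\xi\in\fn_r$.

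Many objects come in families over $k[h]$. A subscript $h$ denotes the family, a subscript $\cl$ denotes its fiber at $h=0$, and no subscript denotes its fiber at $h=1$. The families have a bigrading $(\kappa,q)$, in which $h$ has bidegree $(1,r-1)$. By \emph{Nakayama's lemma} we mean the following statement, for any grading in which $h$ has degree $1$: a graded $k[h]$-module $M$ that is bounded below and satisfies $M=hM$ is zero.

\section{A presentation of the spectral category}\label{s:spec}

This section describes $\QCoh(\sY)$ by generators and relations. The result is Proposition \ref{p:spec}.

\subsection{Torsion modules}

Put
\[
A_h:=k[h]\langle t,y\rangle/([y,t]-ht^r),
\]
with $t$ of bidegree $(0,-1)$ and $y$ of bidegree $(1,0)$. The categories $\sF$, $\sI$ and $\sF'$ below are defined in the same way over bigraded $k[h]$-modules, compatibly with specialization. We write out the case $h=1$.

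Let $\sF_1$ be the category of complexes of right $A$-modules on whose cohomology $t$ is locally nilpotent. It is compactly generated by $\delta:=A/tA$. Let $\sF=\bigoplus_{d\geq0}\sF_d$ be the free symmetric monoidal DG category on $\sF_1$. Explicitly, $\sF_d$ consists of the right modules over
\[
A_d:=A^{\otimes d}\rtimes\Sigma_d
\]
that are torsion for $t_1,\dots,t_d$. It is compactly generated by the Schur functors $\Delta_\lambda$ of $\delta$, where $\lambda$ runs over the partitions of $d$.

The universal bundle $\sE$ on the disc over $\sY$ is a left $A$-module, with $y=t^r\nabla_{\partial_t}$. We obtain a functor
\[
\sF_1\longrightarrow\QCoh(\sY),\qquad M\mapsto M\otimes_A\sE=M\otimes_A(\sE[t^{-1}]/\sE)[-1],
\]
and hence a symmetric monoidal functor $\sF\to\QCoh(\sY)$. It sends $\delta$ to the rank $n$ bundle $\sE/t\sE$.

\subsection{Imposing the rank}

Let $\sS=\bigoplus_d\Rep(\Sigma_d)$ be the free symmetric monoidal DG category on one object. It maps to $\sF$ using $\delta$, and to $\Rep(G)$ using the standard representation. Put
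\[
\sF':=\sF\otimes_{\sS}\Rep(G),\qquad \Det:=\Lambda^n\delta .
\]
Let $\sI\subset\sF$ be the subcategory generated by the $\Delta_\lambda$ for which $\lambda$ has more than $n$ parts. It is the tensor ideal generated by $\Lambda^{n+1}\delta$.

\begin{lemma}\label{l:rank}
\begin{enumerate}[(i)]
\item We have $\sF'=\colim(\sF/\sI\to\sF/\sI\to\cdots)$, where each arrow is $\Det\otimes-$. The $m$-th term maps to $\sF'$ by $M\mapsto\Det^{-m}\otimes M$.
\item A monoidal functor from $\sF$ to a monoidal DG category that kills $\Lambda^{n+1}\delta$ and inverts $\Det$ factors canonically through $\sF'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Schur-Weyl duality, the quotient of $\sS$ by the ideal of $\Lambda^{n+1}$ is the category of polynomial representations of $G$. The colimit of the latter under tensoring with the determinant is $\Rep(G)$. So for an $\sS$-module $\sC$, one computes $\sC\otimes_\sS\Rep(G)$ by performing the same two operations on $\sC$. This gives (i).

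If $\sC$ is the target of a functor as in (ii), it follows that $\sC\to\sC\otimes_\sF\sF'$ is an equivalence of left $\sC$-modules. The right action of $\sF'$ supplies the factorization.
\end{proof}

\subsection{The presentation}

Let $K_1$ act on $h$-connections $ht^r\partial_t+a(t)$, with $a\in\fg[[t]]$, by gauge transformations. Let $\CE_h$ be the continuous Chevalley complex of $t\fg[[t]]$ with coefficients in the functions of $(h,a)$. It is a commutative algebra in $\Rep(G)$, concentrated in degrees $\kappa\geq0$.

\begin{proposition}\label{p:spec}
We have $\sF'_h\simeq\CE_h\mod(\Rep(G))$. At $h=1$, the functor $\sF'\to\QCoh(\sY)$ is an equivalence.
\end{proposition}

\begin{proof}
\emph{Step 1:} Let $\Omega$ be the free associative $k[h]$-algebra on generators $a_s$ ($s\geq0$) of degree $0$ and $c_s$ ($s\geq1$) of degree $1$. Their bidegrees are $(1,s)$ and $(0,s)$. Writing $a=\sum a_st^s$ and $c=\sum c_st^s$, define
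\[
dc=-c^2,\qquad da=[a,c]+ht^r\partial_tc .
\]
Then $d+c$ is a differential on $\Omega[[t]]$ that commutes with $y=ht^r\partial_t+a$. The functor $M\mapsto M\otimes_{A_h}\Omega[[t]]$ sends $\delta$ to $\Omega$. It therefore gives a map of algebras $\End(\delta)\to\Omega$.

We claim that this map is a quasi-isomorphism. At $h=0$, the algebra $\Omega$ is the cobar construction on the graded dual of $k[t]\otimes\Lambda[\zeta]$, where $\zeta$ has degree $1$. Its cohomology is thus $k[a_0]\otimes\Lambda[c_1]$. The cohomology of $\End(\delta_\cl)$ is free graded commutative on $y$ and the class of the extension $A_\cl/t^2$. These two classes map to $a_0$ and $\pm c_1$. Both algebras are bounded below in $\kappa$, so the claim follows from Nakayama's lemma.

\emph{Step 2:} Replacing each generator of $\Omega$ by an $n\times n$ matrix of graded commuting generators produces $\CE_h$. The algebra $\Omega$ is cofibrant, as one sees by ordering its generators $a_0,c_1,a_1,c_2,\dots$. Hence $\CE_h$ is its derived representation algebra \cite{BKhR}. That is, for a commutative DG $k[h]$-algebra $R$, the space of commutative maps $\CE_h\to R$ is the space of associative maps $\Omega\to\Mat_n(R)$.

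By Step 1, the latter is the space of functors $\sF_{1,h}\to R\mod$ together with an identification of the image of $\delta$ with $R^n$. Equivalently, it is the space of symmetric monoidal functors
\[
\sF'_h\otimes_{\Rep(G)}\Vect\longrightarrow R\mod .
\]
The source is generated by its unit, which is compact by Lemma \ref{l:rank}(i). So it is the category of modules over a commutative algebra, and we have identified this algebra with $\CE_h$.

The formula $M\mapsto M\otimes_{A_h}\CE_h^n[[t]]$ defines a $\Rep(G)$-linear symmetric monoidal functor $\sF'_h\to\CE_h\mod(\Rep(G))$. We have shown that it is an equivalence after de-equivariantization, so it is an equivalence.

\emph{Step 3:} Put $h=1$. Raskin proved that $R\Gamma(\sY,-)$ is continuous (\cite{R1} Corollary 3.12.2). Hence the bundles $\sO\otimes V$, for $V$ a finite-dimensional representation of $G$, are compact. They generate $\QCoh(\sY)$. Indeed, the regular representation of $\fL^+G$ is a filtered colimit of iterated extensions of such $V$.

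The Chevalley complex of $t\fg[[t]]$ computes the cohomology of the prounipotent group $K_1$. It therefore gives a symmetric monoidal equivalence from the thick subcategory generated by the $\sO\otimes V$ to the compact objects of $\CE\mod(\Rep(G))$. This equivalence sends $M\otimes_A\sE$ to $M\otimes_A\CE^n[[t]]$. The proposition now follows from Step 2.
\end{proof}

\section{Preliminaries on commuting varieties}\label{s:comm}

Here we state the theorems of Ginzburg and Haiman that govern the classical limit, and we record two consequences.

\subsection{The isospectral commuting variety}

Let $\fC_d$ be the scheme of commuting pairs $(T,Y)$ in $\gl_d$. Consider the variety of such pairs together with an ordering $(t_i,y_i)_{i\leq d}$ of their joint spectrum, and let $\fX_d$ be its normalization. It is finite over $\fC_d$. Let $\sR_d$ be the direct image of its structure sheaf. This is a coherent sheaf on $\fC_d/GL_d$ with an action of $A_{d,\cl}$.

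Let $\widetilde{\gl}_d\to\gl_d\times\bA^d$ be the Grothendieck-Springer map. The direct image of the canonical sheaf along it is the Harish-Chandra D-module. By \cite{HK}, this module is the minimal extension of its restriction to the regular semisimple locus. By \cite{Sa}, the filtered direct image is strict and computes the Hodge filtration. In particular, $\Sigma_d$ acts on this filtered module.

\begin{theorem}[\cite{Gi} Theorems 1.3.3 and 1.3.4]\label{t:ginzburg}
The associated graded of the Harish-Chandra module for the Hodge filtration is $\sO_{\fX_d}$. The variety $\fX_d$ is Cohen-Macaulay.
\end{theorem}

Let $\bO_\lambda\subset\gl_d$ be the nilpotent orbit with Jordan blocks $\lambda$. Put $\sR_\lambda:=\Delta_{\lambda,\cl}\otimes_{A_{d,\cl}}\sR_d$.

\begin{lemma}\label{l:springer}
The sheaf $\sR_d$ is flat over $k[t_1,\dots,t_d]$. The sheaf $\sR_\lambda$ is supported where $T\in\overline{\bO}_\lambda$. Away from the boundary of $\bO_\lambda$, it is the pullback of a line bundle on $\bO_\lambda$ to the conormal bundle $\{T\in\bO_\lambda,\ [T,Y]=0\}$.
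\end{lemma}

\begin{proof}
The variety $\fX_d$ has dimension $d^2+d$. Each fiber of $(t_1,\dots,t_d)$ is finite over a finite union of conormal bundles to adjoint orbits, so it has dimension at most $d^2$. Flatness follows from the Cohen-Macaulay property.

The map $\widetilde{\gl}_d\to\bA^d$ is smooth, and its zero fiber is the Springer resolution. So $\sR_d/(t_1,\dots,t_d)$ is the associated graded of the Springer Hodge module. That module is the sum of the intersection complexes of the $\overline{\bO}_\lambda$, each tensored with the top cohomology of a Springer fiber. These multiplicity spaces are of Tate type, and $\Sigma_d$ acts on them by the Springer representations, up to an overall sign character \cite{BM}. The invariant section $1$ is nonzero over the regular orbit, which fixes the sign. Hence $\sR_\lambda$ is the associated graded of the intersection complex of $\overline{\bO}_\lambda$, and the lemma follows.
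\end{proof}

\subsection{Hilbert schemes}

Let $H_d$ be the Hilbert scheme of $d$ points in $\bA^2$. It classifies a $d$-dimensional space $V$ with commuting operators $T,Y$ and a cyclic vector $v$. It is smooth over $\fC_d/GL_d$.

\begin{theorem}[\cite{Ha}, \cite{BKR}]\label{t:haiman}
The pullback of $\sR_d$ to $H_d$ is the Procesi bundle, and
\[
\Phi(M):=M\otimes_{A_{d,\cl}}\sR_d|_{H_d}
\]
is an equivalence from $A_{d,\cl}$-modules to $\QCoh(H_d)$.
\end{theorem}

The first assertion is the normality of the isospectral Hilbert scheme. For this direction of the McKay equivalence, see \cite{Kr} Proposition 2.9. The functor $\Phi$ is linear over symmetric polynomials. It therefore identifies $\sF_{d,\cl}$ with the complexes supported where $T$ is nilpotent.

Let $H_d^{\leq n}\subset H_d$ be the open locus where $v,Yv,\dots,Y^{n-1}v$ generate $V$ over $k[T]$.

\begin{proposition}\label{p:hilb}
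The functor $\Phi$ induces a fully faithful functor $(\sF/\sI)_{d,\cl}\to\QCoh(H_d^{\leq n})$.
\end{proposition}

\begin{proof}
Let $H_\lambda\subset H_d$ be the locus where $T\in\bO_\lambda$. There $V/TV$ is a cyclic $k[Y]$-module, whose dimension is the number of parts of $\lambda$. So $H_\lambda$ lies in $H_d^{\leq n}$ if $\lambda$ has at most $n$ parts, and is disjoint from it otherwise.

It is therefore enough to prove the following statement for each set of partitions closed downward under dominance: the corresponding $\Phi(\Delta_\lambda)$ generate all complexes supported on the union of the corresponding $H_\lambda$. By induction and Lemma \ref{l:springer}, this reduces to showing that any line bundle generates $\QCoh(H_\lambda)$.

On $H_\lambda$, the cyclic $k[Y]$-modules $T^iV/T^{i+1}V$ have constant dimensions $\lambda'_{i+1}$. So the vectors $Y^jT^iv$ with $j<\lambda'_{i+1}$ form a basis of $V$. Thus $H_\lambda$ lies in a standard affine chart of $H_d$. It is quasi-affine, which gives the claim.
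\end{proof}

\section{Construction of the ramified Satake transform}\label{s:functor}

We now turn to the automorphic side. We define a Hecke functor on which $A$ acts, prove that its powers carry actions of symmetric groups, and verify the relations of Lemma \ref{l:rank}.

\subsection{The Hecke category}

A \emph{frame} of a lattice $L$ is a basis of $L/t^rL$ over $k[t]/t^r$. Thus $\fL G/K_r$ classifies framed lattices. The $!$-fiber of an object of $\sP$ at a framed lattice is a $\fg_r$-module. Objects supported at the standard lattice $L_0$ are the same as $\fg_r$-modules. Let $\bU\in\sP$ be the object that corresponds to $U(\fg_r)$.

The category $\sH$ is monoidal: one convolves over $K_r$ and takes weak invariants for the middle copy of $G_r$. It acts on $\sP$ on the right, commuting with $\fL G$. We normalize so that the forgetful functor $\sH\to\sP$ is $\sK\mapsto\bU\star\sK$. Left multiplication on $\bU$ makes $\fg_r$ act on $\bU\star\sK$ by endomorphisms. We call this the \emph{left action}.

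\subsection{Quot schemes}\label{ss:quot}

We also write $L_0$ for $k[t]^n$. Let $Q_d$ be the smooth variety of submodules $L\subset L_0$ of colength $d$. It is the positive part of the Beilinson-Drinfeld Grassmannian over the space of effective divisors of degree $d$ on $\bA^1$. Its fiber over $d\cdot0$ is a closed subscheme of $\Gr_G$.

Frames form a $G_r$-torsor over $Q_d$. Its Atiyah algebroid $\sT_d$ and the dual bundle have fibers
\[
\sT_d=\Hom(L,L_0)/t^r\End(L),\qquad \sT_d^*=\End(L)/t^r\Hom(L_0,L).
\]
Here $\alpha\in\Hom(L,L_0)$ moves a framed lattice by $1+\epsilon\alpha$.

Let $\sP^d$ be the category of right $U(\sT_d)$-modules, i.e., of weakly equivariant D-modules on the frame bundle. Let $\sH^d$ be its equivariant version. The group acting is that of jets into $G$ along the union of $0$ and the divisor. Equivariance is weak, and it is strong for the kernel of the map to $G_r$. The forgetful functor $\sH^d\to\sP^d$ is conservative and t-exact.

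Composition of modifications defines convolution functors as usual. They make $\bigoplus_d\sH^d$ a monoidal category acting on $\bigoplus_d\sP^d$. On objects supported over $d\cdot0$, they recover the convolution on $\sH$ and $\sP$.

Let $\fM_d\subset\sT_d^*$ be the closed subscheme of pairs $(L,\phi)$ such that $\phi$ preserves $L_0$. The operators $t$ and $-\phi$ induce commuting operators $T$ and $Y$ on $V=L_0/L$. This defines a map
\[
\eta:\fM_d\longrightarrow\fC_d/GL_d .
\]
It is smooth. Indeed, to lift $(V,T,Y)$ one chooses $n$ generators of $V$ over $k[T]$, and then a lift of $-Y$ to $L_0$. The lifts form a torsor for $\Hom(L_0,L)/t^r\Hom(L_0,L)$.

\subsection{The basic Hecke functor}

Let $\Hk\subset Q_e\times Q_{e+1}$ be the smooth variety of pairs $L\supset L'$. Let $p$ and $p'$ be the two projections, and let $z:\Hk\to\bA^1$ be the support of $L/L'$.

Given frames of $L$ and $L'$, the inclusion has a matrix $\mu\in\Mat_n(k[t]/t^r)$. Let $\sT_{\Hk}$ be the Lie algebroid of $G_r\times G_r$-invariant vector fields that are tangent to the fibers of $\mu$. Explicitly,
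\[
\sT_{\Hk}=\{(\alpha,\alpha')\in p^*\sT_e\oplus p'^*\sT_{e+1}\ :\ \alpha'-\alpha\in t^r\Hom(L',L)\}.
\]
This is a subbundle, being the kernel of a surjection onto $\Hom(L',L_0)/t^r\Hom(L',L)$.

Differentiating the determinant of the inclusion gives
\[
\dot z=-z^r\langle1,\alpha'-\alpha\rangle .
\]
So $\sT_{\Hk}$ maps to the Lie algebroid on $\bA^1$ spanned by $t^r\partial_t$. The enveloping algebra of that algebroid is $A$. This is how the order of the pole appears on the automorphic side.

The map $\sT_{\Hk}\to p^*\sT_e$ is surjective, with kernel isomorphic to $\Hom(L',L/L')$. Let $p^!$ be the pullback of right modules, i.e., $p^*$ tensored with the inverse determinant of this kernel. Let $p'_+$ be the direct image of right modules, i.e., $Rp'_*(-\otimes_{U(\sT_\Hk)}p'^*U(\sT_{e+1}))$. Define
\[
\sZ:\sP^e\longrightarrow\sP^{e+1},\qquad \sZ(\sG):=p'_+(p^!\sG\otimes z^*A).
\]
Right multiplication on $A$, composed with the anti-automorphism $t\mapsto t$, $y\mapsto-y$, makes $A$ act on the functor $\sZ$ on the left.

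Consider the D-module induced from $z^*A$ along the inclusion of the vector fields tangent to the fibers of $\mu$. It depends only on the framed pair $L\supset L'$ near $\{0,z\}$. It therefore defines an object $\sZ_1\in\sH^1$, and the projection formula gives $\sZ=-\star\sZ_1$. Put $\sZ_d:=\sZ_1^{\star d}\in\sH^d$. Its underlying object of $\sP^d$ is $\sZ^d(\bU)$.

\subsection{The classical limit}

Replacing all enveloping algebras by their Rees algebras gives a functor $\sZ_h$. We obtain complexes $\sZ_{d,h}=\sZ_h^d(\bU_h)$, which are bounded below in the Rees grading.

\begin{proposition}\label{p:gr}
The complex $\sZ_{d,h}$ is the Rees module of a filtration on $\sZ_d$, which lies in the heart. Up to tensoring with a line bundle on $Q_d$, we have
\[
\gr\sZ_d\simeq\eta^*\sR_d ,
\]
compatibly with the actions of $t_i$ and $y_i$. The symbol of the left action of $\fg_r$ is $\phi\bmod t^r\End(L_0)$.
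\end{proposition}

\begin{proof}
The functor $\sZ_\cl$ is pull-push along a cotangent correspondence, with the line bundle twist coming from $p^!$. Let $u$ denote the symbol of $t^r\partial_t$. The correspondence consists of the triples $(\phi,\phi',u)$ such that
\[
\langle\phi',\alpha'\rangle-\langle\phi,\alpha\rangle=u\langle1,\alpha'-\alpha\rangle\qquad\text{for all }(\alpha,\alpha')\in\sT_{\Hk}.
\]
These equations are independent, since $\sT_\Hk$ is a subbundle. They say that $\phi-u$ and $\phi'-u$ come from a single element of $\Hom(L,L')/t^r\Hom(L_0,L')$. So the correspondence is the vector bundle
\[
C^{(r)}=(\End L\cap\End L')/t^r\Hom(L_0,L')
\]
over $\Hk$. The function $u=-y$ is the eigenvalue on $L/L'$.

All of these definitions make sense for $r=0$, which we indicate by a superscript $(0)$. Consider the smooth projections
\[
\rho:\End(L)/t^r\Hom(L_0,L)\longrightarrow\End(L)/\Hom(L_0,L)
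\]
from $\sT_e^*$ to $T^*Q_e$. The space $C^{(r)}$ is the base change of $C^{(0)}$ along $\rho:\sT^*_{e+1}\to T^*Q_{e+1}$, compatibly with the maps to $T^*Q_e$. The line bundle twist does not depend on $r$. Flat base change gives $\sZ_\cl\circ\rho^*\simeq\rho^*\circ\sZ^{(0)}_\cl$. Since $\bU_\cl=\rho^*k$, we obtain
\[
\sZ_{d,\cl}\simeq\rho^*\sZ^{(0)}_{d,\cl}.
\]

Now $\sZ_{d,h}^{(0)}$ is the filtered direct image to $Q_d\times\bA^d$ of the canonical sheaf of the variety of chains $L_0\supset L_1\supset\dots\supset L_d$. This variety is the base change of the Grothendieck-Springer map along the smooth map $Q_d\to\gl_d/GL_d$. So Theorem \ref{t:ginzburg} identifies $\sZ_{d,\cl}$ with a twist of $\eta^*\sR_d$.

In particular, $\sZ_{d,\cl}$ lies in degree $0$. By Nakayama's lemma, $\sZ_{d,h}$ also lies in degree $0$, and it has no $h$-torsion.

Where the $t_i$ are distinct, the symbol of the left action can be read off from the correspondences $C^{(r)}$. The formula holds everywhere because $\sR_d$ is flat over $k[t_1,\dots,t_d]$.
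\end{proof}

\subsection{Fusion}

\begin{proposition}\label{p:fusion}
The action of $A^{\otimes d}$ on $\sZ_d\in\sH^d$ extends to a filtered action of $A_d$. These actions are compatible with the isomorphisms $\sZ_d\star\sZ_e\simeq\sZ_{d+e}$. They induce the standard action on $\eta^*\sR_d$.
\end{proposition}

\begin{proof}
View $\sZ_d$ as a quasicoherent sheaf on $Q_d\times\bA^d$. We must make it $\Sigma_d$-equivariant. We first do so over two open subsets of $\bA^d$.

Let $V_1$ be the locus where the $t_i$ are distinct. Over $V_1$, a chain is the same as a point of $Q_d$ with an ordering of its divisor. At most one step of the chain fails to be invertible modulo $t^r$. Hence the Lie algebroid of the composite correspondence consists of the vector fields that preserve the matrix of $L_d/t^r\to L_0/t^r$. This description is symmetric, so $\Sigma_d$ acts over $V_1$.

Let $V_2$ be the locus where all $t_i$ are nonzero. Over $V_2$, all the $L_i/t^r$ are identified with $L_0/t^r$. So $\sZ_d=\sZ_d^{(0)}\otimes U(\fg_r)$ as a filtered module, and $\Sigma_d$ acts through its action on the Harish-Chandra module. The two actions agree on $V_1\cap V_2$.

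The complement of $V_1\cup V_2$ has codimension at least $2$. Each step of the filtration on $\sZ_d$ is flat over $\bA^d$, by Proposition \ref{p:gr} and Lemma \ref{l:springer}. So each step is the underived direct image of its restriction to $V_1\cup V_2$, and the action extends uniquely. By flatness, its compatibility with the jet group and with convolution can be checked on $V_1\cap V_2$, where it is clear.

Over $V_1$, the section $1$ of $\sR_d$ corresponds to a volume form on $Q_d$ divided by the Vandermonde determinant. We therefore twist the action just constructed by the sign character. This preserves the compatibility with convolution, and it gives the standard action on $\eta^*\sR_d$.
\end{proof}

The objects $\sZ_d$ lie in the heart, so the mapping spaces between them are discrete. Hence Proposition \ref{p:fusion} defines a monoidal functor to $\bigoplus_d\sH^d$ from the $k$-linear category with objects $d\geq0$ and endomorphism algebras $A_d$. No higher coherences have to be supplied. Extending by colimits and restricting to torsion modules, we obtain a monoidal functor
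\[
\TT:\sF\longrightarrow\sH,\qquad \TT(M)=M\otimes_{A_d}\sZ_d\quad(M\in\sF_d).
\]
We also write $\TT(M)$ for the underlying object of $\sP^d$. It has a Rees version $\TT_h(M)=M\otimes_{A_{d,h}}\sZ_{d,h}$.

\subsection{Schur functors}

For a partition $\lambda$ with at most $n$ parts, let $\Gr^\lambda$ be the $\fL^+G$-orbit of $L=t^\lambda L_0$. Put
\[
\fs_\lambda:=(\End L_0\cap\End L)/t^r(\End L_0\cap\End L).
\]
The map $\phi\mapsto(\phi,t^{-\lambda}\phi t^\lambda)$ embeds $\fs_\lambda$ in $\fg_r\times\fg_r$.

\begin{lemma}\label{l:schur}
If $\lambda$ has more than $n$ parts, then $\TT_h(\Delta_\lambda)=0$. Otherwise, $\TT(\Delta_\lambda)$ is supported on the closure of $\Gr^\lambda$. Its $!$-fiber at $t^\lambda$ is a shift of a $U(\fg_r)$-bimodule $J_\lambda$, which has a good filtration with $\gr J_\lambda=k[\fs_\lambda]$.
\end{lemma}

\begin{proof}
By flatness, $\TT_h(\Delta_\lambda)$ is the Rees module of a filtered module $\sN$ whose associated graded is a twist of $\eta^*\sR_\lambda$. The $k[T]$-module $L_0/L$ has $n$ generators. So Lemma \ref{l:springer} gives the first two assertions.

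Now remove the boundary of $\Gr^\lambda$. Then $\gr\sN$ is the pullback of a line bundle $\sL$ on $\Gr^\lambda$ to the vector bundle with fibers
\begin{equation}\label{eq:support}
(\End L_0\cap\End L)/t^r\Hom(L_0,L).
\end{equation}
So $\sL$ is the lowest step of the filtration, and it generates the filtration.

Let $\sN'\subset\sN$ be generated by $\sL$ under the operators tangent to $\Gr^\lambda$, with the filtration generated by $\sL$. By Kashiwara's lemma, $\sN$ is the direct image of $\sN'$. This identification respects the filtrations, since both are generated by $\sL$.

The conormal bundle of $\Gr^\lambda$ in $\sT_d^*$ has fibers $t^r(\End L_0\cap\End L)/t^r\Hom(L_0,L)$. Hence $\gr\sN'$ is the pullback of $\sL$ to the quotient of \eqref{eq:support} by this subbundle. The fiber of that quotient at $t^\lambda$ is $\fs_\lambda$. In particular, $\sN'$ is flat over $\Gr^\lambda$, and we take $J_\lambda$ to be its fiber at $t^\lambda$.
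\end{proof}

\subsection{The Satake transform}\label{ss:sat}

Take $\lambda=(1^n)$. Then $\Gr^\lambda$ is the point $tL_0$, and $\fs_\lambda$ is the diagonal. So $J_\lambda$ is freely generated as a filtered right module by a vector $w$. The group $\fL^+G$ acts on the line $kw$ by a character. Moreover, $\xi w=w\xi+\chi(\xi)w$ for a character $\chi$ of $\fg_r$.

Thus $\TT(\Det)$ is obtained from the unit of $\sH$ by translating by the central element $t$ and twisting by a character. In particular, it is invertible. We also have $\TT(\Lambda^{n+1}\delta)=0$. By Lemma \ref{l:rank} and Proposition \ref{p:spec}, the functor $\TT$ factors through a monoidal functor
\[
\Sat:\QCoh(\sY)\longrightarrow\sH .
\]
By construction, $\Sat(M\otimes_A\sE)=M\otimes_A\sZ_1$ for $M\in\sF_1$. In this sense, $\Sat$ sends the universal connection to the minuscule Hecke functor.

We will need a filtered form of this discussion. Let $\iota:Q_d\to Q_{d+n}$ be the closed embedding $L\mapsto tL$. By base change, $\sZ_h$ commutes with $\iota_+$. Applying $\sZ_h^d$ to the isomorphism $\TT_h(\Det)\simeq\iota_+\bU_h$ gives a natural isomorphism
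\begin{equation}\label{eq:shift}
\TT_h(\Det\otimes M)\simeq\iota_+\TT_h(M).
\end{equation}
The required $\Sigma_d$-equivariance is an identity between maps of Rees modules. It can be checked at $h=1$, where it follows from monoidality. The isomorphism \eqref{eq:shift} respects the left action of $\fn_r$, since $\chi$ vanishes on $\fn_r$.

\section{The Whittaker category}\label{s:whit}

In this section we state the main theorem and prove that our functor generates its target. We then compute maps out of the vacuum object.

\subsection{The main theorem}

For a coweight $\lambda$, let $S^\lambda=\fL N\cdot t^\lambda L_0\subset\Gr_G$. Its closure is the union of the $S^\mu$ with $\mu\leq\lambda$. Write $i_\lambda^!:\sP\to\fg_r\mod$ for the $!$-fiber at $t^\lambda$.

The stabilizer of $t^\lambda L_0$ in $\fL N$ is $t^\lambda\fL^+Nt^{-\lambda}$. It acts on frames through a quotient $N_r$. The character $\psi$ descends to this quotient exactly when $\lambda$ is dominant, and we then call the result $\psi_\lambda$.

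As in the unramified case (cf. \cite{Ga}), there are no nonzero Whittaker objects on $S^\lambda$ unless $\lambda$ is dominant. For $\lambda$ dominant, $i_\lambda^!$ identifies them with $\fg_r\mod^{N_r,\psi_\lambda}$. Since $N_r$ is unipotent, this category is compactly generated by
\[
\bW_\lambda:=\psi_\lambda\otimes_{U(\fn_r)}U(\fg_r).
\]
We call $\bW:=\bW_0$ the Gelfand-Graev module.

Let $\Vac\in\Whit(\sP)$ be the $*$-extension from $S^0$ of the object with fiber $\bW$. There is no dominant $\mu<0$, so
\begin{equation}\label{eq:vac}
\Hom(\Vac,\sG)=\Hom_{\fg_r}(\bW,i_0^!\sG),\qquad \sG\in\Whit(\sP).
\end{equation}
In particular, $\Vac$ is compact.

\begin{theorem}\label{t:main}
The functor
\[
\CS:\QCoh(\sY)\longrightarrow\Whit(\sP),\qquad E\mapsto\Vac\star\Sat(E),
\]
is an equivalence of $\QCoh(\sY)$-module categories.
\end{theorem}

The proof is completed in \S\ref{ss:end}.

\subsection{Generation}

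\begin{proposition}\label{p:gen}
The image of $\CS$ generates $\Whit(\sP)$ under colimits.
\end{proposition}

\begin{proof}
For $\lambda$ dominant, let $V_\lambda$ be the corresponding irreducible representation, and put $\sG_\lambda=\CS(\sO\otimes V_\lambda)$. We claim that $\sG_\lambda$ is supported on the closure of $S^\lambda$, and that $i_\lambda^!\sG_\lambda$ is a shift of $\bW_\lambda$.

Translating by a power of $t$, we may assume that $\lambda$ is a partition. Then $\sG_\lambda=\Vac\star\TT(\Delta_\lambda)$. The closure of $\Gr^\lambda$ lies in that of $S^\lambda$, which gives the assertion about supports.

The fiber at $t^\lambda$ is an integral over $t^\lambda\overline{\Gr}{}^{-w_0\lambda}$. This variety meets $S^0$ only in the point $L_0$ (\cite{MV} Theorem 3.2). So we may replace $\Vac$ by $\bW$, placed at $L_0$. Up to a shift, we obtain
\[
i_\lambda^!\sG_\lambda=\psi\otimes_{U(\fn_r)}J_\lambda .
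\]
The symbols of the left action of $\fn_r$ are the coefficients of the strictly lower triangular entries of $\phi\bmod t^r$. They are independent linear functions on $\fs_\lambda$. The map $\phi\mapsto t^{-\lambda}\phi t^\lambda$ sends their zero locus isomorphically onto $\fb_r=\fn_r^\perp$.

So the tensor product lies in degree $0$, and its associated graded is $\mathrm{Sym}(\fg_r/\fn_r)$. It is therefore induced from a character of $\fn_r$. By equivariance, the character is $\psi_\lambda$. This proves the claim.

Now let $\sG\in\Whit(\sP)$ be nonzero. Choose a minimal dominant $\lambda$ with $i_\lambda^!\sG\neq0$. The $!$-restriction of $\sG$ to the closure of $S^\lambda$ is $*$-extended from $S^\lambda$. Hence $\Hom(\sG_\lambda,\sG)$ is a shift of $\Hom(\bW_\lambda,i_\lambda^!\sG)$, which is nonzero.
\end{proof}

\subsection{Maps out of the vacuum}\label{ss:first}

Put $I=K_r\cdot\fL^+N$. We view $\psi$ as a character of $I$ through $I/K_r=N_r$.

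\begin{lemma}\label{l:relevant}
Let $\sG\in\sP$ be $(I,\psi)$-equivariant. Let $L\neq L_0$ be a lattice in the neutral component of $\Gr_G$, defined over any extension field of $k$. If $e_1\in L$, then the $!$-fiber of $\sG$ at $L$ vanishes.
\end{lemma}

\begin{proof}
Suppose that the fiber is nonzero. Then $\psi$ vanishes on the stabilizer of a framed point over $L$, whose Lie algebra is $\mathrm{Lie}(I)\cap t^r\End(L)$. Taking orthogonal complements, we find an element
\[
\phi\in\End(L)\cap(f+\fb[[t]]+t^r\fg[[t]]).
\]
The vectors $e_1,\phi e_1,\dots,\phi^{n-1}e_1$ form a basis of $L_0$, and they lie in $L$. So $L_0\subset L$. The two lattices lie in the same component, so they are equal.
\end{proof}

\begin{lemma}\label{l:av}
For $\sK\in\sH$, the natural map $i_0^!(\bW\star\sK)\to i_0^!(\Vac\star\sK)$ is an isomorphism.
\end{lemma}

\begin{proof}
The functor $\Av_*^{K_r}$ commutes with the action of $\sH$, and it does not change $i_0^!$. So it is enough to show that $\Av_*^{K_r}(\Vac)$ is supported at $L_0$. This object is $(I,\psi)$-equivariant, and its $!$-fibers vanish outside $K_r\cdot S^0$. Every lattice in $S^0$ contains $e_1$, so Lemma \ref{l:relevant} applies.
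\end{proof}

Let $\fc\subset f+\fb$ be the space of companion matrices, which differ from $f$ only in the first row. Conjugation gives an isomorphism $N\times\fc\simeq f+\fb$. Let $\fb'\subset\fg$ be the subalgebra spanned by the $E_{ij}$ with $i\geq j\geq2$. The symbols of a basis of $\fb'_r$ are independent equations for $\fc_r$ inside $f+\fb_r$.

\begin{lemma}\label{l:kostant}
For $M\in\fg_r\mod^{N_r,\psi}$, the composition
\[
\Hom_{\fg_r}(\bW,M)\longrightarrow M\longrightarrow M\otimes_{U(\fb'_r)}k
\]
is an isomorphism. The algebra $\End(\bW)$ lies in degree $0$, and it has a filtration with associated graded $k[\fc_r]$.
\end{lemma}

\begin{proof}
Both functors are continuous, so we may take $M=\bW$. Give $E_{ij}t^s$ the Kazhdan degree $1+i-j$. The induced filtration on $\bW$ is bounded below, and $\gr\bW=k[f+\fb_r]$. On associated graded complexes, our map becomes the restriction map
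\[
C^\bullet(\fn_r,k[f+\fb_r])\longrightarrow k[\fc_r].
\]
This is an isomorphism because $f+\fb_r\simeq N_r\times\fc_r$.
\end{proof}

\section{Full faithfulness}\label{s:ff}

It remains to compare $R\Gamma(\sY,E)$ with $\Hom(\Vac,\CS(E))$. We write the second complex as a Koszul complex and deform it over $k[h]$. The comparison is then made at $h=0$.

\subsection{A chart}\label{ss:chart}

Let $U_m\subset Q_{nm}$ be the open set where the $t^se_i$ with $s<m$ form a basis of $L_0/L$. Its points are the lattices $bL_0$, where
\[
b=t^m+\beta,\qquad \beta=\sum_{s<m}\beta^{(s)}t^s\in\fg[t].
\]
The matrix $b$ provides a frame. So over $U_m$ we have $U(\sT_{nm})=\sD(U_m)\otimes U(\fg_r)$.

By division with remainder, a point of $\sT^*_{nm}$ has a unique representative $\phi$ with
\[
b^{-1}\phi b=\phi'+t^r\pi,\qquad\deg\phi'<r,\quad\deg\pi<m .
\]
The symbol of $\xi\in\fg_r$ is $\langle\phi',\xi\rangle$. The constant vector field $\dot\beta$ is given by $\alpha=\dot\beta b^{-1}$. Computing the residue at infinity shows that its symbol is $\Res\tr(\pi b^{-1}\dot\beta)dt$. So for fixed $j$, the symbols of the $\partial/\partial\beta_{ij}^{(s)}$ are obtained from the coefficients of the $j$-th row of $\pi$ by a unitriangular substitution over $k[U_m]$.

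The module $\sZ_{d,h}$ is graded by Rees degree, by loop rotation, and by the diagonal torus of $G$. Let $\kappa$ be the Rees degree plus the principal grading of the torus. Let $q$ be the loop degree plus $r-1$ times the Rees degree. We choose signs so that the bidegrees are
\[
\beta_{ij}^{(s)}:(j-i,\ s-m),\qquad
h\,\partial/\partial\beta_{ij}^{(s)}:(1+i-j,\ r-1+m-s),\qquad
hE_{ij}t^s:(1+i-j,\ r-1-s).
\]
This is compatible with the bigrading of $A_h$. The character $U_h(\fn_r)\to k[h]$ given by $h\xi\mapsto\psi(\xi)$ is homogeneous. We shift the bigrading of $\Det$ so that \eqref{eq:shift} is homogeneous of bidegree zero.

\subsection{The coefficient functor}\label{ss:coeff}

For $M\in\sF_{nm,h}$, apply the following four commuting operations to $\Gamma(U_m,\TT_h(M))$:
\begin{enumerate}[(a)]
\item take $\psi$-coinvariants for the left action of $U_h(\fn_r)$;
\item take the Koszul cochain complex of the functions $\beta_{i1}^{(s)}$;
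\item take coinvariants for the operators $h\,\partial/\partial\beta_{ij}^{(s)}$ with $j\geq2$;
\item take coinvariants for the right action of $U_h(\fb'_r)$.
\end{enumerate}
Call the result $\coeff_m(M)$. By Lemma \ref{l:schur}, this functor factors through $(\sF/\sI)_{nm,h}$.

The map $\iota$ identifies $U_m$ with the subspace $\beta^{(0)}=0$ of $U_{m+1}$. So \eqref{eq:shift} gives
\begin{equation}\label{eq:transition}
\coeff_{m+1}(\Det\otimes M)\simeq\coeff_m(M)\otimes_{k[h]}\DR_m .
\end{equation}
Here $\DR_m$ is the polynomial de Rham complex in the $n$ variables $h\,\partial/\partial\beta^{(0)}_{i1}$, with its differential multiplied by $h$. Its even generators have bidegrees $(i,m+r)$. Its odd generators have bidegrees $(i-1,m+1)$. All of these degrees are nonnegative.

The element $1\in\DR_m$ defines a map $\coeff_m(M)\to\coeff_{m+1}(\Det\otimes M)$. By Lemma \ref{l:rank}(i), we obtain a functor on the part of $\sF'_h$ where the center of $G$ acts trivially:
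\[
\coeff(\Det^{-m}\otimes M):=\underset{j}{\colim}\ \coeff_{m+j}(\Det^j\otimes M).
\]
The element $1\in\bU_h$ gives compatible classes $\varepsilon_m\in\coeff_m(\Det^m)$. Evaluation on these classes defines natural maps
\[
\theta_m:\Hom_{\sF/\sI}(\Det^m,M)\longrightarrow\coeff_m(M).
\]
Their colimit is a natural map $\theta:\Hom_{\sF'}(1,E)\to\coeff(E)$.

\begin{lemma}\label{l:hone}
At $h=1$, the map $\theta$ identifies with the map $\Hom(\sO,E)\to\Hom(\Vac,\CS(E))$ induced by $\CS$.
\end{lemma}

\begin{proof}
Let $E=\Det^{-m}\otimes M$. Operation (a) produces the translate of $\bW\star\Sat(E)$ by $t^m$. Operation (b) is its $!$-restriction to the subspace $\beta e_1=0$. The lattices in this subspace contain $t^me_1$. So by Lemma \ref{l:relevant}, the restriction is supported at $\beta=0$.

For a D-module supported at the origin, operation (c) computes the $!$-fiber there. Thus (a), (b) and (c) together give $i_0^!(\bW\star\Sat(E))$. By Lemma \ref{l:av}, Lemma \ref{l:kostant} and \eqref{eq:vac}, we obtain
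\[
\Hom(\Vac,\CS(E))\xrightarrow{\ \sim\ }\coeff_m(M).
\]
This map evaluates a morphism on the generator of $\bW$, includes the $!$-fiber, and passes to coinvariants. It is therefore compatible with \eqref{eq:transition}, and it sends $\id_{\Vac}$ to $\varepsilon_m$. The lemma follows from Yoneda's lemma.
\end{proof}

\subsection{The comparison in the classical limit}

Let $P_m$ be the polynomial algebra on $nr$ generators of bidegrees $(j,s)$, where $1\leq j\leq n$ and $m\leq s<m+r$.

\begin{proposition}\label{p:classical}
At $h=0$, there is a natural bigraded isomorphism
\[
\coeff_m(M)\simeq\Hom_{\sF/\sI}(\Det^m,M)\otimes P_m ,
\]
under which $\theta_m$ is $\id\otimes1$.
\end{proposition}

\begin{proof}
\emph{Step 1:} Put $d=nm$. Let $\fM^\circ\subset\fM_d$ be the open set where $e_1,Ye_1,\dots,Y^{n-1}e_1$ generate $V$ over $k[T]$. Taking $v=e_1$ lifts $\eta$ to a map
\[
\nu:\fM^\circ\longrightarrow H_d^{\leq n}.
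\]
It is smooth and surjective, by the description of $\eta$ in \S\ref{ss:quot}. By Proposition \ref{p:gr}, the restriction of $\TT_\cl(M)$ to $\fM^\circ$ is $\nu^*\Phi(M)$, up to a line bundle that is trivial over $U_m$.

Let $Z\subset H_d^{\leq n}$ be the zero scheme of the section $T^mv$ of the tautological bundle $V$. Over $Z$, the vectors $Y^jv$ with $j<n$ form a basis of $V$ over $k[t]/t^m$. So $Z$ is the affine space of monic polynomials of degree $n$ over $k[t]/t^m$. It has codimension $d$, and the section is regular.

The scheme $\nu^{-1}(Z)$ is the locus $L=t^mL_0$ in $\fM^\circ$. It is open in the space $\fg[t]/t^{m+r}$ of possible $\phi$. By \eqref{eq:shift}, the restriction of $\TT_\cl(\Det^m)$ to $\fM^\circ$ is the structure sheaf of this locus. By faithful flatness, $\Phi(\Det^m)$ restricts on $H_d^{\leq n}$ to a line bundle on $Z$. This line bundle is trivial, up to a shift of bigrading. Proposition \ref{p:hilb} now gives
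\begin{equation}\label{eq:hilbhom}
\Hom_{\sF/\sI}(\Det^m,M)\simeq\Hom_{H_d^{\leq n}}(\sO_Z,\Phi(M)).
\end{equation}

\emph{Step 2:} At $h=0$, each of the operations (a)--(d) is a Koszul complex for functions on $\fM_d$. The equations for (a) say that $\phi\in f+\fb_r$ modulo $t^r$. Those for (b) say that $t^me_1\in L$.

On the support of $\TT_\cl(M)$, the operator $T$ is nilpotent. There these equations force $L=t^mL_0$, as in Lemma \ref{l:relevant}, and they force the point to lie in $\fM^\circ$. So we may compute on $\fM^\circ$.

Up to sign, the functions $\beta_{i1}^{(s)}$ are the coordinates of $T^mv$. Hence operation (b) turns $\nu^*\Phi(M)$ into $\nu^*R\mathcal{H}om(\sO_Z,\Phi(M))$. This is a complex on $\nu^{-1}(Z)$, where $\beta=0$.

On $\nu^{-1}(Z)$, the remaining equations are independent affine linear functions of $\phi$. Those for (a) and (d) put $\phi$ in companion form modulo $t^r$. Those for (c) kill all rows of $\pi$ except the first. So they cut out the companion matrices over $k[t]/t^{m+r}$.

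The map $\nu$ from this space to $Z$ is reduction modulo $t^m$, up to signs. The forgotten coefficients generate $P_m$. Together with \eqref{eq:hilbhom}, this gives the desired isomorphism, up to a shift of bigrading that does not depend on $M$.

\emph{Step 3:} Take $M=\Det^m$. On the right side, $H^0$ is $k[Z]\otimes P_m$. Its part of lowest $\kappa$-degree is spanned by $\id\otimes1$. On the left side, \eqref{eq:transition} shows that the part of lowest $\kappa$-degree in $H^0$ is spanned by $\varepsilon_m$. So these two classes correspond, after rescaling the isomorphism. It follows that the shift of bigrading is zero and that $\theta_m=\id\otimes1$.
\end{proof}

\begin{corollary}\label{c:classical}
At $h=0$, the map $\theta$ is an isomorphism.
\end{corollary}

\begin{proof}
Let $M\in\sF_{nm,\cl}$ be compact and bigraded. By Proposition \ref{p:classical} and \eqref{eq:hilbhom}, the cohomology of $\coeff_m(M)$ is finitely generated over $k[Z]\otimes P_m$. So it lies in degrees $q\geq-c$ for some $c$.

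By \eqref{eq:transition}, the same bound holds for $\coeff_{m+j}(\Det^j\otimes M)$ for all $j$. Hence it holds for the source of $\theta_{m+j}$, which is a direct summand. The cone of $\theta_{m+j}$ is that source tensored with the augmentation ideal of $P_{m+j}$. So the cone lies in degrees $q\geq m+j-c$. The colimit of these cones over $j$ vanishes.
\end{proof}

\begin{rem}
For $E=1$, the corollary and \eqref{eq:transition} compute the relative cohomology of $(\fg[[t]],\fg)$ with coefficients in functions on $\fg[[t]]$. The answer has even generators of bidegrees $(i,s)$ for $s\geq0$, and odd generators of bidegrees $(i-1,s)$ for $s\geq1$, where $1\leq i\leq n$. This agrees with the theorem of Fishel, Grojnowski and Teleman \cite{FGT}.
\end{rem}

\subsection{Convergence}

To pass from $h=0$ to $h=1$, we need a lower bound on $\kappa$. This requires an argument, because some of the coordinates $\beta_{ij}^{(s)}$ have negative $\kappa$-degree.

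\begin{lemma}\label{l:bounded}
For $M\in\sF_{nm,h}$ compact, the cohomology of $\coeff(\Det^{-m}\otimes M)$ is bounded below in $\kappa$.
\end{lemma}

\begin{proof}
By \eqref{eq:transition}, it is enough to treat $\coeff_m(M)$. Operation (d) is a finite Chevalley complex, so we may omit it.

\emph{Step 1:} Let $R$ be the tensor product over $k[h]$ of $\sD_h(U_m)$ with the copy of $U_h(\fg_r)$ that acts on the left. We claim that $\Gamma(U_m,\TT_h(M))$ is a perfect complex of bigraded $R$-modules.

The algebra $R$ is noetherian of finite global dimension, and $M$ is perfect over $A_{nm,h}$. So it suffices to show that $\Gamma(U_m,\sZ_{nm,h})$ is finitely generated over $R$. By Proposition \ref{p:gr}, this follows once we know that the functions on $\fM_{nm}|_{U_m}$ are generated by $\beta$, $\pi$ and $\phi\bmod t^r$.

On $\fM_{nm}$, the matrix $\phi$ is the polynomial part of the expansion of $b(\phi'+t^r\pi)b^{-1}$ at infinity. Taking the polynomial part of $b\phi'b^{-1}$ is a unitriangular operator on polynomials $\phi'$ of degree $<r$. So we can solve for $\phi'$, which proves the claim.

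\emph{Step 2:} Let $C$ be the result of operations (a) and (b). Let $x=\beta_{ij}^{(s)}$ with $j\geq2$. The localization $C[x^{-1}]$ vanishes at $h=0$, by Step 2 of the proof of Proposition \ref{p:classical}. So $h$ acts invertibly on it. It also vanishes at $h=1$, by the proof of Lemma \ref{l:hone}. Since it is graded, it is zero.

Therefore $C$ is unchanged if we take local cohomology along the coordinates $\beta_{ij}^{(s)}$ with $i>j\geq2$. We insert this operation between (b) and (c).

\emph{Step 3:} By Step 1, it is now enough to apply the resulting sequence of operations to the free module $R$. Up to shifts, the answer is
\[
(\psi\otimes_{U_h(\fn_r)}U_h(\fg_r))\otimes k[h\,\partial/\partial\beta_{i1}^{(s)}]\otimes k[\beta_{ij}^{(s)}]_{j\geq2,\ i\leq j}\otimes\bigotimes_{x}k[x^{\pm1}]/k[x].
\]
Here $x$ runs over the $\beta_{ij}^{(s)}$ with $i>j\geq2$, which have negative $\kappa$-degree. By the formulas in \S\ref{ss:chart}, every factor is bounded below in $\kappa$.
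\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:end}

Let $E=\sO\otimes V$, where $V$ is an irreducible representation of $G$. We first show that
\begin{equation}\label{eq:ff}
\Hom(\sO,E)\longrightarrow\Hom(\Vac,\CS(E))
\end{equation}
is an isomorphism.

Suppose that the center of $G$ acts nontrivially on $V$. Then the source vanishes. The target vanishes as well, because the two objects are supported on different components of $\Gr_G$.

Otherwise, $E=\Det^{-m}\otimes\Delta_\lambda$ for a partition $\lambda$ of $nm$, and this formula lifts $E$ to $\sF'_h$. Consider $\theta$ over $k[h]$. Its source is bounded below in $\kappa$ by Proposition \ref{p:spec}. So is its target, by Lemma \ref{l:bounded}. It is an isomorphism at $h=0$ by Corollary \ref{c:classical}. By Nakayama's lemma, it is an isomorphism. Setting $h=1$ and applying Lemma \ref{l:hone}, we see that \eqref{eq:ff} is an isomorphism.

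The functor $\CS$ is $\QCoh(\sY)$-linear, and the objects $\sO\otimes V$ are dualizable. Since $\Vac$ is compact, their images are compact. By duality, \eqref{eq:ff} implies that $\CS$ is fully faithful on these objects. They are compact generators of $\QCoh(\sY)$, so $\CS$ is fully faithful. By Proposition \ref{p:gen}, it is an equivalence. \qed

\subsection{Proofs of the corollaries}\label{ss:cor}

The functor $\Whit$ commutes with relative tensor products. Hence
\[
\Whit(\Pi_\sigma)=\Whit(\sP)\otimes_{\QCoh(\sY)}\QCoh(S)=\QCoh(S).
\]
This is Corollary \ref{c:mult}.

The bi-Whittaker category acts on $\Whit(\sP_r)=\Whit(\DD(\fL G))\otimes_{\DD(\fL G)}\sP_r$, and this action commutes with $\sH_r$. By Theorem \ref{t:main}, the $\QCoh(\sY_r)$-linear endofunctors of $\Whit(\sP_r)$ form the monoidal category $\QCoh(\sY_r)$. This gives the functors in Corollary \ref{c:biwhit}.

As $r$ varies, the images of the $\fL G$-equivariant forgetful functors $\sP_r\to\DD(\fL G/K_r)\to\DD(\fL G)$ generate the target. The same holds after taking Whittaker coinvariants. So an object of the bi-Whittaker category that acts by zero on every $\Whit(\sP_r)$ is zero.

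Finally, Theorem \ref{t:main} and \eqref{eq:vac} give $R\Gamma(\sY,\sO)\simeq\End(\bW)$. The left side is commutative. By Lemma \ref{l:kostant}, the right side lies in degree $0$ and has associated graded $k[\fc_r]$. This proves Corollary \ref{c:functions}. \qed

\end{document}
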